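\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\KK}{\mathscr{K}}
\newcommand{\JJ}{\mathscr{J}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\lle}{\preccurlyeq}
\newcommand{\gge}{\succcurlyeq}
\newcommand{\Mod}[1]{\ (\textup{mod}\ #1)}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[First moment of quadruple product $L$-functions]{The first moment of quadruple product $L$-functions in the weight aspect}
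\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the central value of the $L$-function of degree $16$ attached to the tensor product of four primitive cusp forms of level one. Averaging over the forms and their weights, we prove an asymptotic formula with a power saving error term. In particular, infinitely many of these central values are non-zero. The off-diagonal terms are controlled by a reciprocity law for products of four Kloosterman sums with independent moduli.
\end{abstract}

\keywords{quadruple product $L$-functions; Rankin-Selberg convolution; non-vanishing; Petersson trace formula; Kloosterman sums.}
\subjclass[2020]{Primary: 11F67; Secondary: 11F11, 11F66, 11L05.}

\maketitle

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

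Mean values are the principal analytic means of showing that $L$-functions do not vanish at the centre of the critical strip. A conjectural answer is available for a wide range of families (see \cite{CFKRS}), but when the degree is large even the first moment is rarely known. Tensor products of modular forms provide a natural sequence of test cases, the product of $d$ forms having degree $2^d$.

For $d=2$ the first two moments can be evaluated; see, for example, \cite{KMV, WW}. For $d=3$ the central value is essentially the square of a period, and this led Feigon and Whitehouse \cite{FW} and Guan \cite{G} to exact averages and non-vanishing results. For $d=4$ the analytic continuation follows from a theorem of Ramakrishnan \cite{R}, which identifies the $L$-function with a Rankin-Selberg convolution on $GL(4)\times GL(4)$. However, its central value is not known to be the square of a period, or even to be non-negative. As far as we know, no central moment of this family has been evaluated, and it has not been shown that infinitely many of its central values are non-zero.

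Here we solve both problems for holomorphic forms of level one. Let $H_k$ be the set of primitive cusp forms of even weight $k$ for the full modular group. For $\bk=(k_1,\dots,k_4)$ and $\ff=(f_1,\dots,f_4)$ in $H_{\bk}:=H_{k_1}\times\dots\times H_{k_4}$ we put
\begin{equation*}
L(\ff,s):=L(f_1\otimes f_2\otimes f_3\otimes f_4,s),\qquad
\omega(\ff):=\prod_{j=1}^4\omega(f_j).
\end{equation*}
The central point is $s=1/2$, and $\omega(f)=\Gamma(k-1)(4\pi)^{1-k}\langle f,f\rangle^{-1}$ is the harmonic weight of $f\in H_k$. Furthermore, let
\begin{equation*}
Q(\bt):=\prod_{\pm,\pm,\pm}|t_1\pm t_2\pm t_3\pm t_4|,
\end{equation*}
and let $\Omega$ be the set of all $\bt\in(\R^+)^4$ with distinct coordinates and $Q(\bt)\ne0$.

\begin{thm}\label{mainthm}
Let $h\in C_0^\infty(\Omega)$. For any $\epsilon>0$, as $K\to\infty$, we have
\begin{multline}\label{eq:main}
\sum_{\bk\in(2\Z)^4}h\left(\frac{\bk}{K}\right)\sum_{\ff\in H_{\bk}}\omega(\ff)L(\ff,1/2)\\
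=\frac{\zeta^2(2)\zeta(3)}{16}K^4\int_{\Omega}h(\bt)\left(8\log\frac{K}{4\pi}+\log Q(\bt)+c_0\right)d\bt
+O(K^{15/4+\epsilon}).
\end{multline}
Here $c_0=2\gamma+8\zeta'(2)/\zeta(2)+6\zeta'(3)/\zeta(3)$, where $\gamma$ is Euler's constant.
\end{thm}

\begin{cor}\label{cor:nonvanishing}
Let $\mathcal U\subset(\R^+)^4$ be a non-empty open set and let $\epsilon>0$. For all sufficiently large $K$ there are at least $K^{4-\epsilon}$ quadruples $\ff$ with $\bk/K\in\mathcal U$ and $L(\ff,1/2)>0$.
\end{cor}

The closest results on $GL(4)$ concern a fixed form with a varying twist by $GL(1)$ or $GL(2)$; see Radziwi{\l}{\l} and Yang \cite{RY}, Blomer, Li and Miller \cite{BLM}, and Chandee and Li \cite{CL}. A moment of total degree $13$ for Siegel modular forms was recently computed by Blomer and Das \cite{BD}.

Our family has about $K^8$ members and its conductor is of size $K^{16}$. This modest ratio is misleading, because each of the four Petersson formulas has to deal with the whole length $K^8$ of the approximate functional equation. The off-diagonal part is a sum of the products
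\begin{equation*}
S(n,1;c_1)S(n,1;c_2)S(n,1;c_3)S(n,1;c_4),\qquad n\le K^8,\quad c_j\le K^2,
\end{equation*}
and Weil's bound for it exceeds the main term by a factor of about $K^4$.

The proof proceeds as follows. In Lemma \ref{lem:coeff} we write the Dirichlet series so that $n$ is a free variable, with a constraint on the remaining indices which makes all later estimates summable. The diagonal term, evaluated in Lemma \ref{lem:diagonal}, is governed by the invariants of $2\times2\times2\times2$ tensors. Their Hilbert series is taken from Luque and Thibon \cite{LT}.

We then apply Poisson summation in $n$ modulo $c_1c_2c_3c_4$. The dual variable $r$ has size at most $K^2$, and a factor $K$ is still to be saved. Lemma \ref{lem:reciprocity} shows that the dual exponential sum, multiplied by the stationary phase of the dual integral, is essentially periodic in $c_1,\dots,c_4$ \emph{modulo $r$}. Thus the sums over the moduli become complete, and two of them give the required cancellation; see Lemma \ref{lem:secondtype}. The frequency $r=0$ has, in absolute value, the size of the main term. In Section \ref{sec:zero} we show that its bulk vanishes by the orthogonality of Bessel functions.

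Poisson summation for a product of two Kloosterman sums with different moduli was used by Herman \cite{He} in the context of beyond endoscopy. The cancellation of an archimedean phase against an arithmetic one is familiar from the work of Conrey and Iwaniec \cite{CI}.

We remark that the conductor drops on the set $Q(\bt)=0$, which also contains the $L$-functions having a pole. Corollary \ref{cor:nonvanishing} gives only about the square root of the size of the family, since its proof relies on the convexity bound.

Throughout, $e(x)=\exp(2\pi ix)$, and $\epsilon>0$ is arbitrarily small and may change from line to line. We write $A\lle B$ for $A\ll K^{\epsilon}B$. A quantity is \emph{negligible} if it is $O(K^{-A})$ for every $A$. We often use that, for $b,x\le K^{O(1)}$, the number of $a\le x$ with $a\mid b^\infty$ is $\lle1$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
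\section{Main tools}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Two oscillatory integrals}

Let $\widehat f(\xi)=\int f(v)e(-\xi v)dv$. For a Schwartz function $f$ and real $\lambda\ne0$, $\mu$ we have the Fresnel formula
\begin{equation}\label{eq:fresnel}
\int f(v)e(\lambda v^2+2\mu v)dv=\frac{e\left(\frac{\sgn\lambda}{8}-\frac{\mu^2}{\lambda}\right)}{|2\lambda|^{1/2}}
\int\widehat f(\xi)e\left(-\frac{\mu\xi}{\lambda}-\frac{\xi^2}{4\lambda}\right)d\xi.
\end{equation}

\begin{lem}\label{lem:fresnel}
Let $f$ be supported in a fixed compact subset of $\R^+$ and have bounded derivatives of every order. Unless $|\lambda|\asymp|\mu|$, the left-hand side of \eqref{eq:fresnel} is $O((1+|\lambda|+|\mu|)^{-A})$ for every $A$. For $|\lambda|\gg1$ it equals
\begin{equation*}
e(-\mu^2/\lambda)|\lambda|^{-1/2}f^*(\mu/\lambda,1/\lambda),
\end{equation*}
where $f^*(a,b)$ and all its partial derivatives are $O((1+|a|)^{-A})$. If $f$ depends on parameters with bounded derivatives, the last bound also holds for the derivatives in these parameters.
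\end{lem}

\begin{proof}
Integrate by parts on the left-hand side of \eqref{eq:fresnel} for the first assertion, and on the right-hand side for the others.
\end{proof}

For $\phi\in C_0^\infty(\R^+)$ and $x>0$ let
\begin{equation*}
\JJ_\phi(x):=\frac{2\pi}{K}\sum_{k\equiv0\Mod 2}i^k\phi\left(\frac kK\right)J_{k-1}(4\pi x).
\end{equation*}
The first part of the next lemma is a version of \cite[Lemma~5.8]{Iw} with a negligible error.

\begin{lem}\label{lem:bessel}
There are smooth functions $W_\phi^{\pm}$, vanishing for $x<K^{2-\epsilon}$ and satisfying $x^a(W_\phi^{\pm})^{(a)}(x)\ll_a1$ for all $a\ge0$, such that
\begin{equation}\label{eq:bessel}
\JJ_\phi(x)=x^{-1/2}\sum_{\pm}e(\pm2x)W^{\pm}_\phi(x)+O(\min(1,x)K^{-A}).
\end{equation}
If $\phi_1$ and $\phi_2$ have disjoint supports, then
\begin{equation}\label{eq:orth}
\int_0^\infty\Psi(x)\frac{dx}{x}\ll K^{-A},\qquad
\Psi(x):=\frac{(W_{\phi_1}^+W_{\phi_2}^-+W_{\phi_1}^-W_{\phi_2}^+)(x)}{x}.
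\end{equation}
\end{lem}

\begin{proof}
For $x\le1$ formula \eqref{eq:bessel} follows from the power series of $J_{k-1}$. In general, we insert
$J_{k-1}(4\pi x)=\int_0^1e((k-1)v-2x\sin2\pi v)dv$ and apply Poisson summation in $k$. This gives
\begin{equation*}
\JJ_\phi(x)=\pi\sum_\pm(\pm i)\int_{\R}\widehat\phi(Ku)e(u\pm2x\cos2\pi u)du.
\end{equation*}
With a negligible error we insert a fixed smooth cutoff $\eta(u)$, supported in $|u|\le1/4$ and equal to one near the origin. After the substitution $v=K\sin\pi u$ the integral becomes
\begin{equation*}
\frac{e(\pm2x)}{K}G\left(\mp\frac{4x}{K^2}\right),\qquad G(\lambda):=\int g(v)e(\lambda v^2)dv,
\end{equation*}
where $g(v)dv=K\widehat\phi(Ku)e(u)\eta(u)du$. The function $g$ lies in a bounded subset of the Schwartz space. By \eqref{eq:fresnel} we have $G^{(a)}(\lambda)\ll(1+|\lambda|)^{-1/2-a}$.

Next, put $\psi_a(u)=e(u)\eta(u)\sin^a\pi u$. The moments
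\begin{equation*}
\int g(v)v^adv=K^a\int\phi(t/K)\widehat{\psi_a}(t)dt
\end{equation*}
are negligible, because $\phi$ vanishes near $0$. By Taylor's formula, $G(\lambda)$ is negligible for $|\lambda|\ll K^{-\epsilon}$. Hence we may take for $W^\pm_\phi(x)$ the function $\pm\pi i x^{1/2}K^{-1}G(\mp4x/K^2)$, smoothly cut off at $x\asymp K^{2-\epsilon}$.

Finally, $\int_0^\infty J_{k-1}(x)J_{l-1}(x)x^{-1}dx=0$ for distinct positive even $k$ and $l$. Therefore $\int_0^\infty\JJ_{\phi_1}(x)\JJ_{\phi_2}(x)x^{-1}dx=0$. Since $J_{k-1}(x)\ll x^{-1/3}$ uniformly in $k$, we may truncate this integral at a large power of $K$ and insert \eqref{eq:bessel}. The terms containing $e(\pm4x)$ are negligible by partial integration, and \eqref{eq:orth} follows.
\end{proof}

\subsection{Reciprocity for four Kloosterman sums}\label{sec:rec}

In this subsection $q$ is a positive integer and $q_1,\dots,q_4$ are positive divisors of $q$ of the form
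\begin{equation}\label{eq:ell}
q_j=q_0\ell_j^2,\qquad q_0\ge1,\quad \ell_j\in\Z.
\end{equation}
The integers $\ell_j$ may have either sign. For a quadruple $\bc$ of positive integers we put
\begin{equation*}
P:=c_1c_2c_3c_4,\qquad\beta:=\sqrt{q_0}\sum_{j=1}^4\frac{\ell_j}{c_j},\qquad
D(\bc):=\gcd\left(P,\frac{q_1P}{c_1},\dots,\frac{q_4P}{c_4}\right).
\end{equation*}
We call a quadruple \emph{linked} if every prime $p\nmid q$ which divides one of its entries divides at least two of them.

For $r\in\Z$ consider
\begin{equation*}
\KK(\bc;r):=\frac1P\sum_{n\Mod P}e\left(-\frac{rn}{P}\right)\prod_{j=1}^4S(nq_j,1;c_j).
\end{equation*}
Weil's bound gives
\begin{equation}\label{eq:weil}
\KK(\bc;r)\ll P^{1/2+\epsilon}.
\end{equation}
Let $e_p$ be the characters of $\Q_p/\Z_p$ such that $e(x)=\prod_pe_p(x)$ for $x\in\Q$. Opening the Kloosterman sums, we find $\KK=\prod_p\KK_p$ with
\begin{equation*}
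\KK_p(\bc;r)=\sum_{a_1,\dots,a_4}e_p\Biggl(\sum_{j=1}^4\frac{1}{a_jc_j}\Biggr).
\end{equation*}
Here $a_j\in\Z_p^\times$ runs over the classes modulo $c_j\Z_p$, subject to
\begin{equation}\label{eq:cong}
\sum_{j=1}^4q_ja_j\frac{P}{c_j}\equiv r\Mod{P\Z_p}.
\end{equation}
This definition makes sense for all non-zero $c_j\in\Z_p$.

\begin{lem}\label{lem:support}
Let $D_p$ be the $p$-part of $D(\bc)$. Then $|\KK_p(\bc;r)|\le D_p$, and $\KK_p(\bc;r)=0$ unless $D_p\mid r$. Moreover, $\KK_p(\bc;r)=0$ if $p\mid r$, $p\nmid q$ and $p$ divides exactly one $c_j$.
\end{lem}

\begin{proof}
The left-hand side of \eqref{eq:cong} defines a homomorphism $\bigoplus_j\Z_p/c_j\Z_p\to\Z_p/P\Z_p$ between groups of the same order. Its image is generated by $D_p$, so its kernel has order $D_p$. In the last case of the lemma the left-hand side of \eqref{eq:cong} is a unit, and there are no solutions.
\end{proof}

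\begin{lem}\label{lem:reciprocity}
Let $r\ne0$ and $\KK_p^*(\bc;r):=\KK_p(\bc;r)e_p(-\beta^2P/r)$.
\begin{enumerate}
\item If $p\nmid qr$, then $\KK_p^*(\bc;r)=1$ when $p$ divides at most one $c_j$, and $\KK_p^*(\bc;r)=0$ otherwise.
\item For any $p$ and $m_j\in\Z_p^\times$, the value $\KK_p^*(m_1c_1,\dots,m_4c_4;r)$ depends on the $m_j$ only modulo $r\Z_p$.
\end{enumerate}
\end{lem}

\begin{proof}
Expanding $\beta^2$, we obtain
\begin{equation}\label{eq:phase}
\sum_j\frac1{a_jc_j}-\frac{\beta^2P}{r}
=\frac1r\Biggl(\sum_j\frac{r-q_ja_jP/c_j}{a_jc_j}-\sum_{i\ne j}q_0\ell_i\ell_j\frac{P}{c_ic_j}\Biggr).
\end{equation}
Reducing \eqref{eq:cong} modulo $c_j$ shows that every term in the bracket belongs to $\Z_p$.

Let $p\nmid qr$. Then \eqref{eq:phase} lies in $\Z_p$. The congruence \eqref{eq:cong} has one solution if $p$ divides at most one $c_j$, and none otherwise. This proves (1).

For (2) put $m=m_1m_2m_3m_4$. When $c_j$ is replaced by $m_jc_j$, we substitute $m_ja_j/m$ for $a_j$. The numbers $q_ja_jP/c_j$, and hence the congruence \eqref{eq:cong}, do not change. The terms in the bracket of \eqref{eq:phase} are multiplied by $m/m_j^2$ and $m/(m_im_j)$, respectively. Since these terms are integral, only the classes of the $m_j$ modulo $r\Z_p$ matter.
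\end{proof}

\begin{lem}\label{lem:complete}
Let $p$ be odd, $p\nmid A$ and $u,v\in\Z$. The sum
\begin{equation*}
\sideset{}{^*}\sum_{x,y\Mod{p^a}}e\left(\frac{Axy(1+\bar x+\bar y)^2+ux+vy}{p^a}\right)
\end{equation*}
over units is at most $3p$ in absolute value if $a=1$, and at most $2p^{3a/2}$ for any $a\ge1$.
\end{lem}

\begin{proof}
With $y=tx$ the numerator becomes $At(x+1+\bar t)^2+(u+vt)x$. For fixed $t$, the sum over all $x$ is a Gauss sum of absolute value $p^{a/2}$, and the sum over multiples of $p$ is at most $p^{a/2}$. This gives the second bound.

For $a=1$ we evaluate the Gauss sum. Up to a factor of absolute value $\sqrt p$, independent of $t$, it equals $\left(\frac tp\right)e((bt+b'\bar t)/p)$ for certain integers $b,b'$. The sum over $t$ is a Sali\'e sum, a Gauss sum or zero, so it is at most $2\sqrt p$. The terms with $x=0$ contribute less than $p$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
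\section{Preliminary evaluation}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $\lambda_f(n)$ be the normalized Hecke eigenvalues of $f\in H_k$. By Deligne's theorem, $\lambda_{f_j}(p)=\alpha_j(p)+\alpha_j(p)^{-1}$ with $|\alpha_j(p)|=1$. For $\Re s>1$ we have
\begin{equation*}
L(\ff,s)=\prod_p\prod_{\pm,\pm,\pm,\pm}\left(1-\frac{\alpha_1(p)^{\pm1}\alpha_2(p)^{\pm1}\alpha_3(p)^{\pm1}\alpha_4(p)^{\pm1}}{p^s}\right)^{-1}.
\end{equation*}
From now on $\bk/K$ lies in the support of $h$ and $K$ is large. Then the $k_j$ are distinct, and the eight even numbers
\begin{equation*}
\nu=|(k_1-1)\pm(k_2-1)\pm(k_3-1)\pm(k_4-1)|
\end{equation*}
are all of size $K$.

By \cite[Theorem~M]{R}, the products $f_1\boxtimes f_2$ and $f_3\boxtimes f_4$ are automorphic representations of $GL(4)$, self-dual and unramified at all primes. They are cuspidal, since forms of level one are not dihedral and forms of different weights are not twists of each other. They are distinct, since no $\nu$ vanishes. Hence, by the theory of Rankin-Selberg convolutions (see \cite{Co}), the function $L_\infty(\bk,s)L(\ff,s)$ with
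\begin{equation*}
L_\infty(\bk,s):=\prod_\nu(2\pi)^{-s}\Gamma(s+\nu/2)
\end{equation*}
is entire and bounded in vertical strips. It satisfies a functional equation under $s\mapsto1-s$ with sign $\prod_\nu i^{\nu+1}$. This sign is $+1$, because $\sum_\nu\nu\equiv8(k_1-1)\equiv0\Mod4$.

We say that $(q;\bq)=(q;q_1,\dots,q_4)$ is \emph{admissible} if $q$ is squarefull (possibly $q=1$), each $q/q_j$ is the square of an integer, and
\begin{equation}\label{eq:constraint}
q_1q_2q_3q_4\le q^2.
\end{equation}
In this case \eqref{eq:ell} holds with $q_0$ squarefree.

\begin{lem}\label{lem:coeff}
There are integers $0\le b(q;\bq)\ll q^\epsilon$, vanishing unless $(q;\bq)$ is admissible, such that for $\Re s>1$
\begin{equation*}
L(\ff,s)=\sum_{q,\bq}b(q;\bq)\sum_{n=1}^\infty\frac{1}{(nq)^s}\prod_{j=1}^4\lambda_{f_j}(nq_j).
\end{equation*}
Furthermore,
\begin{equation}\label{eq:hilbert}
\sum_{q=1}^\infty\frac{b(q;1,1,1,1)}{q^s}=\zeta(2s)\zeta^2(4s)\zeta(6s).
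\end{equation}
\end{lem}

\begin{proof}
Consider the representation $E=(\C^2)^{\otimes4}$ of $SL_2(\C)^4$. For $\mu\in\Z^4$ let $m(d,\mu)$ be the dimension of the space of highest weight vectors of weight $\mu$ in $\Sym^dE$. It vanishes unless $0\le\mu_j\le d$ and $\mu_j\equiv d\Mod2$. The coefficient of $p^{-ds}$ in $L(\ff,s)$ is $\sum_\mu m(d,\mu)\prod_j\lambda_{f_j}(p^{\mu_j})$.

Let $v\in E$ be a highest weight vector; its weight is $\mathbf 1=(1,1,1,1)$. The algebra $\Sym E$ is a domain. So $vx$ is fixed by the upper unipotent subgroup if and only if $x$ is. Therefore
\begin{equation*}
m'(d,\mu):=m(d,\mu)-m(d-1,\mu-\mathbf1)
\end{equation*}
is the dimension of the image of the above space in $\Sym^d(E/\C v)$. All weights of $E/\C v$ have coordinate sum at most $2$. Hence $m'(d,\mu)=0$ unless $\sum_j\mu_j\le2d$. In particular, $m'(1,\mu)=0$ for all $\mu$.

Define $b$ multiplicatively by $b(p^d;p^{\mu_1},\dots,p^{\mu_4})=m'(d,\mu)$. The first assertion follows from $m(d,\mu)=\sum_{i\ge0}m'(d-i,\mu-i\mathbf1)$ and $m'(d,\mu)\le\dim\Sym^dE$. Finally, $m'(d,0)=m(d,0)$ is the dimension of the space of invariants of degree $d$, and by \cite[Section~II]{LT}
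\begin{equation*}
\sum_{d\ge0}m(d,0)t^d=\frac{1}{(1-t^2)(1-t^4)^2(1-t^6)}.\qedhere
\end{equation*}
\end{proof}

The approximate functional equation \cite[Theorem~5.3]{IK} now reads
\begin{equation}\label{eq:afe}
L(\ff,1/2)=2\sum_{q,\bq}b(q;\bq)\sum_{n=1}^\infty\frac{V_{\bk}(nq)}{\sqrt{nq}}\prod_{j=1}^4\lambda_{f_j}(nq_j),
\end{equation}
where
\begin{equation}\label{eq:V}
V_{\bk}(x)=\frac1{2\pi i}\int_{(2)}\frac{L_\infty(\bk,1/2+u)}{L_\infty(\bk,1/2)}\frac{e^{u^2}}{x^u}\frac{du}{u}
\ll K^\epsilon\left(1+\frac{x}{K^8}\right)^{-A}
\end{equation}
for $x\ge1$. We sum over each $f_j$ by the Petersson formula
\begin{equation}\label{eq:petersson}
\sum_{f\in H_k}\omega(f)\lambda_f(m)\lambda_f(n)=\delta_{m=n}+2\pi i^k\sum_{c=1}^\infty\frac{S(m,n;c)}{c}J_{k-1}\left(\frac{4\pi\sqrt{mn}}{c}\right).
\end{equation}
The product of the four diagonal terms contributes to \eqref{eq:main} the amount
\begin{equation*}
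M^D:=2\sum_{\bk}h\left(\frac{\bk}K\right)\sum_{q=1}^\infty\frac{b(q;1,1,1,1)}{\sqrt q}V_{\bk}(q).
\end{equation*}

To describe the other terms, let $\phi_1,\dots,\phi_4\in C_0^\infty(\R^+)$ have pairwise disjoint supports, and let $w$ be smooth with support in $[1,2]$. Put
\begin{equation*}
\OO_j(m):=\sum_{c=1}^\infty\frac{S(m,1;c)}{c}\JJ_{\phi_j}\left(\frac{\sqrt m}{c}\right),\qquad
T:=\sum_{n=1}^\infty\frac{w(n/X)}{\sqrt{nq}}\prod_{j=1}^4\OO_j(nq_j).
\end{equation*}
All implied constants in the estimates for these sums will depend only on $\epsilon$, on the supports, and on bounds for finitely many derivatives of $w$ and the $\phi_j$.

\begin{lem}\label{lem:reduction}
Suppose that
\begin{equation}\label{eq:goal1}
\sum_{m\le K^{4+\epsilon}}\frac{|\OO_j(m^2)|}{m}\lle K^{-1/4},
\end{equation}
and that for all admissible $(q;\bq)$ and all $X\ge1/2$ with $qX\lle K^8$
\begin{equation}\label{eq:goal2}
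T\lle q^{-1/2}K^{-1/4}.
\end{equation}
Then the left-hand side of \eqref{eq:main} equals $M^D+O(K^{15/4+\epsilon})$.
\end{lem}

\begin{proof}
By a partition of unity we may assume that $h$ is supported in the interior of a box $I_1\times\dots\times I_4$, where the $I_j\subset\R^+$ are disjoint compact intervals. In the terms other than $M^D$ we split the sum over $n$ smoothly into ranges $n\asymp X$. Those with $qX>K^{8+\epsilon}$ are negligible.

Move the contour in \eqref{eq:V} to $\Re u=\epsilon$ and truncate it at $|\Im u|=\log K$. By Stirling's formula, the function
\begin{equation*}
h_u(\bt):=h(\bt)\frac{L_\infty(K\bt,1/2+u)}{K^{8u}L_\infty(K\bt,1/2)}
\end{equation*}
has derivatives $\lle1$ of every order. For fixed cutoffs $\eta_j$ supported in $I_j$ we have
\begin{equation*}
h_u(\bt)=\int_{\R^4}\widehat{h_u}(\xi)\prod_{j=1}^4\eta_j(t_j)e(\xi_jt_j)\,d\xi,\qquad\widehat{h_u}(\xi)\lle(1+|\xi|)^{-A}.
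\end{equation*}
The estimates \eqref{eq:goal1} and \eqref{eq:goal2} are homogeneous in each test function. When applied to $\phi_j(t)=\eta_j(t)e(\xi_jt)$, with $(n/X)^{-u}$ absorbed into $w$, they therefore lose only a fixed power of $1+|\xi|+|u|$. Hence we may treat the weight as $\prod_j\phi_j(k_j/K)$. By \eqref{eq:petersson},
\begin{equation}\label{eq:average}
\frac1K\sum_k\phi_j\left(\frac kK\right)\sum_{f\in H_k}\omega(f)\lambda_f(m)=A_j\delta_{m=1}+\OO_j(m),\qquad A_j\ll1.
\end{equation}
In particular, $\OO_j(m)\ll m^\epsilon$ by Deligne's bound.

Suppose that the diagonal term is chosen for some, but not all, indices. Then $n=1$ and some $q_i=1$. So $q=l^2$ is a square, and each $q_j=m_j^2$ with $m_j\mid l$. These terms contribute
\begin{equation*}
\lle K^4\sum_{j=1}^4\sum_{l\le K^{4+\epsilon}}\frac1l\sum_{m\mid l}|\OO_j(m^2)|\lle K^{15/4}.
\end{equation*}
The products of four off-diagonal terms contribute $\lle K^{15/4}\sum_qq^{-1/2}$, where $q\lle K^8$ is squarefull. This is also $\lle K^{15/4}$.
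\end{proof}

We now insert \eqref{eq:bessel} into $T$ and apply Poisson summation in $n$ modulo $P$. The signs in \eqref{eq:bessel} are recorded as the signs of the numbers $\ell_j$ in \eqref{eq:ell}. Up to a negligible error,
\begin{equation}\label{eq:poisson}
T=\sum_{\ell_1,\dots,\ell_4}\sum_{\bc}\frac1P\sum_{r\in\Z}\KK(\bc;r)I(\bc;r).
\end{equation}
The outer sum has $16$ terms and, with $x_j=\sqrt{nq_j}/c_j$,
\begin{equation}\label{eq:I}
I(\bc;r)=\int_0^\infty\frac{w(n/X)}{\sqrt{nq}}\prod_{j=1}^4\frac{W_{\phi_j}^{\sgn\ell_j}(x_j)}{\sqrt{x_j}}\,e\left(2\beta\sqrt n+\frac{rn}{P}\right)dn.
\end{equation}
Let $T_0$ and $T_1$ be the parts of \eqref{eq:poisson} with $r=0$ and $r\ne0$, respectively.

Most of the time we localize smoothly to $c_j\asymp C_j$ and include the cutoff in $I(\bc;r)$. There are $\lle1$ such boxes. On a box we use the parameters
\begin{equation*}
\rho:=\frac{qX}{K^8},\quad y_j:=\frac{\sqrt{Xq_j}}{K^2C_j},\quad y:=\prod_jy_j,\quad
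\sigma:=\frac{\sqrt{q_1q_2q_3q_4}}{q},\quad\Lambda:=\frac{qy}{\rho}.
\end{equation*}
We have $\rho\lle1$, $y_j\gge1$, $\Lambda\gge q$, and $\sigma\le1$ by \eqref{eq:constraint}. The main case to keep in mind is $q=1$ with all these parameters of size one. Directly from the definitions,
\begin{equation}\label{eq:sizes}
C_j=\frac{K^2}{y_j}\sqrt{\frac{\rho q_j}{q}}\lle K^2,\qquad
C_iC_j\gge\frac{K^4}{\Lambda}\ \ (i\ne j),\qquad
C:=\prod_jC_j=\frac{X\rho\sigma}{y}.
\end{equation}

\begin{lem}\label{lem:integral}
Let $|r|\asymp R$, where $R=0$ is allowed, and put $Z:=RX/C$. Then $I(\bc;r)\ll(q\Lambda)^{-1/2}$. Up to a negligible error in \eqref{eq:poisson}, we may assume that
\begin{equation}\label{eq:range}
|\beta|\sqrt X\lle1+Z,\qquad Z\lle K^2y.
\end{equation}
For $Z\ge1$ we have
\begin{equation}\label{eq:stationary}
\frac{I(\bc;r)}{P}=\frac{e(-\beta^2P/r)}{C(q\Lambda Z)^{1/2}}U_r(\bc),
\end{equation}
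where $U_r$ is a smooth function supported on the box and
\begin{equation}\label{eq:U}
\prod_j\left(C_j\frac{\partial}{\partial c_j}\right)^{a_j}U_r(\bc)\ll
\left(1+\frac{|\beta|\sqrt X}{Z}\right)^{-A}\prod_j\left(1+\frac{K^2y_j}{Z}\right)^{a_j}.
\end{equation}
\end{lem}

\begin{proof}
Substitute $n=Xv^2$ in \eqref{eq:I} and take out the factor $X(Xq)^{-1/2}K^{-4}y^{-1/2}=(q\Lambda)^{-1/2}$. What remains is an integral as in Lemma \ref{lem:fresnel}, with parameters $c_j/C_j$ and
\begin{equation*}
\lambda=\frac{rX}{P},\qquad\mu=\beta\sqrt X\ll K^2\max_jy_j\lle K^2y.
\end{equation*}
We have $|\lambda|\asymp Z$ and $\mu^2/\lambda=\beta^2P/r$. This gives \eqref{eq:range} and \eqref{eq:stationary}.

The ratio $\mu/\lambda=\beta P/(r\sqrt X)$ is a sum of four monomials. The $j$-th monomial is a constant times $P/c_j$ and has size $K^2y_j/Z$. The operator $c_j\partial/\partial c_j$ deletes it and preserves the other three. Hence \eqref{eq:U} follows from the chain rule and the rapid decay of $f^*$.
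\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Diagonal main term}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{lem}\label{lem:diagonal}
We have
\begin{equation*}
M^D=\frac{\zeta^2(2)\zeta(3)}{16}K^4\int_{\Omega}h(\bt)\left(8\log\frac{K}{4\pi}+\log Q(\bt)+c_0\right)d\bt+O(K^{3+\epsilon}).
\end{equation*}
\end{lem}

\begin{proof}
By \eqref{eq:hilbert} and \eqref{eq:V}, the coefficient of $h(\bk/K)$ in $M^D$ is
\begin{equation*}
\frac{2}{2\pi i}\int_{(2)}\zeta(1+2u)\zeta^2(2+4u)\zeta(3+6u)\frac{L_\infty(\bk,1/2+u)}{L_\infty(\bk,1/2)}e^{u^2}\frac{du}{u}.
\end{equation*}
We move the contour to $\Re u=-1/8$, where the integral is $O(1/K)$. The double pole at $u=0$ contributes
\begin{equation*}
\zeta^2(2)\zeta(3)\left(c_0+\sum_\nu\left(\frac{\Gamma'}{\Gamma}\left(\frac{\nu+1}{2}\right)-\log2\pi\right)\right).
\end{equation*}
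The sum over $\nu$ equals $8\log(K/4\pi)+\log Q(\bk/K)+O(1/K)$. It remains to replace the sum over $\bk\in(2\Z)^4$ by an integral.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Zero frequency}\label{sec:zero}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

By Lemma \ref{lem:support}, only linked quadruples $\bc$ occur in $T_0$. By \eqref{eq:weil} and Lemma \ref{lem:integral}, we may assume that $|\beta|\lle X^{-1/2}$, and any set $\mathcal C$ of quadruples in a box contributes
\begin{equation}\label{eq:zerotrivial}
\lle(q\Lambda)^{-1/2}\sum_{\bc\in\mathcal C}P^{-1/2}.
\end{equation}
Put $\beta_{ij}:=\sqrt{q_0}(\ell_i/c_i+\ell_j/c_j)$. We call a term of $T_0$ \emph{paired} if the indices can be split into two pairs $\{i,j\}$, $\{k,l\}$ with $\beta_{ij}=\beta_{kl}=0$.

\begin{lem}\label{lem:unpaired}
The terms of $T_0$ which are not paired contribute $\lle q^{-1/2}K^{-1/4}$.
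\end{lem}

\begin{proof}
Assign each prime $p\mid P$, $p\nmid q$, to one pair $\{i,j\}$ with $p\mid(c_i,c_j)$. Let $g_{ij}$ be the product of the primes assigned to $\{i,j\}$, and let $g$ be the product of the six numbers $g_{ij}$. Then
\begin{equation*}
c_i=t_i\prod_{j\ne i}g_{ij},\qquad P=tg^2,\qquad t:=t_1t_2t_3t_4\mid(qg)^\infty.
\end{equation*}
Let $N:=K^{1/2}/\Lambda$. By \eqref{eq:zerotrivial} it suffices to show that $\sum t^{-1/2}g^{-1}\lle N^{-1/2}$. For given $g_{ij}$ there are $\lle1$ choices of the $t_i$. So the terms with $t>N$ satisfy this bound.

Now let $t\le N$; in particular, $N\ge1$ and $\Lambda\le K^{1/2}$. By \eqref{eq:sizes} we have $g^2\gge K^8\Lambda^{-2}N^{-1}\ge K^7$. By symmetry we may assume that $g_{12}\gge K^{7/12}$.

Suppose first that $|\beta_{12}|\ge NX^{-1/2}$. Fix the $t_i$ and the other five $g_{ij}$. The box then prescribes the order of magnitude $G$ of $g_{12}$. The number $\beta_{34}$ is fixed, while $\beta_{12}$ is proportional to $1/g_{12}$. Hence the condition $|\beta_{12}+\beta_{34}|\lle X^{-1/2}$ confines $g_{12}$ to an interval of length $\lle G/N$. It follows that
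\begin{equation*}
\sum\frac1{g_{12}}\lle\frac1N+\frac1G\lle\frac1N.
\end{equation*}
The remaining variables contribute $\lle\sum_{t\le N}t^{-1/2}\ll N^{1/2}$, as required.

It remains to show that $|\beta_{12}|<NX^{-1/2}$ is impossible. We have
\begin{equation*}
NX^{-1/2}=K^{-7/2}\Lambda^{-1}(q/\rho)^{1/2}\lle K^{-7/2}.
\end{equation*}
So both $\beta_{12}$ and $\beta_{34}$ would be $\lle K^{-7/2}$ in absolute value. As $c_j\lle K^2$, the integers
\begin{equation*}
\ell_1c_2+\ell_2c_1,\qquad\ell_3c_4+\ell_4c_3
\end{equation*}
would be $\lle K^{1/2}$. The first is divisible by $g_{12}$, hence is zero. The second is then non-zero, as the term is not paired, and so $g_{34}\lle K^{1/2}$. Moreover, $c_1$ and $c_2$ have the same part prime to $q$. Thus $g_{13}g_{14}\mid t_2$ and $g_{23}g_{24}\mid t_1$. Consequently $c_3c_4\le tg_{34}^2\lle K^{3/2}$, whereas $c_3c_4\gge K^{7/2}$ by \eqref{eq:sizes}.
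\end{proof}

\begin{lem}\label{lem:paired}
The paired terms of $T_0$ contribute $\lle q^{-1/2}K^{-1}$.
\end{lem}

\begin{proof}
If a term is paired in two ways, then all the ratios $|\ell_j|/c_j$ coincide. A box contains $O(C^{1/4})$ such quadruples. By \eqref{eq:zerotrivial} and \eqref{eq:sizes} they contribute $\lle q^{-1/2}K^{-2}$. Hence it is enough to treat the sum of all terms with $\beta_{12}=\beta_{34}=0$. In this sum we do not localize $\bc$.

Fix $c_3,c_4,\ell_3,\ell_4$ and the variable $n\asymp X$ in \eqref{eq:I}. The condition $\beta_{12}=0$ means that $\ell_1\ell_2<0$ and
\begin{equation*}
c_1=u_1c,\qquad c_2=u_2c,\qquad u_i:=|\ell_i|/(\ell_1,\ell_2)
\end{equation*}
for some integer $c\ge1$. Then $x_1=x_2=\Theta/c$, where $\Theta=(\ell_1,\ell_2)\sqrt{nq_0}\ge\sqrt X$. With $\Psi$ as in \eqref{eq:orth}, we claim that
\begin{equation}\label{eq:pairclaim}
\sum_{c=1}^\infty\frac{\KK(u_1c,u_2c,c_3,c_4;0)}{u_1u_2c^2}\Psi\left(\frac\Theta c\right)\lle\frac{\sqrt{c_3c_4}}{KX^{1/4}}.
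\end{equation}
This suffices. Indeed, the factors with $j=3,4$ in \eqref{eq:I} are together $\lle K^{-2}$, and $\sum(c_3c_4)^{-1/2}\lle1$ over the pairs with $\beta_{34}=0$. So the total is
\begin{equation*}
\lle(X/q)^{1/2}K^{-3}X^{-1/4}\lle q^{-1/2}K^{-1}.
\end{equation*}

To prove \eqref{eq:pairclaim}, write $c=c'm$ with $c'\mid(qc_3c_4)^\infty$ and $(m,qc_3c_4)=1$. There are $\lle1$ choices of $c'$, and we fix one. For $p\mid m$, congruence \eqref{eq:cong} says that $u_1a_1+u_2a_2\in c\Z_p$, and then every term of $\KK_p$ equals $1$. For $p\mid qc_3c_4$ we replace $a_1,a_2$ by $ma_1,ma_2$. This shows that $\KK_p$ depends only on $m$ modulo $u_1u_2c'$. Therefore, with Euler's function $\varphi$,
\begin{equation*}
\KK(u_1c,u_2c,c_3,c_4;0)=\varphi(m)E(m),
\end{equation*}
where $E$ has period $u_1u_2c'$. By \eqref{eq:weil} we have $E(m)\lle c'(u_1u_2c_3c_4)^{1/2}$. As $\Psi\lle K^{-2}$, the sum over $m$ is trivially
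\begin{equation}\label{eq:pair1}
\lle\frac{\sqrt{c_3c_4}}{K^2c'\sqrt{u_1u_2}}.
\end{equation}

For a second bound, let $F(m):=m^{-1}\Psi(\Theta/(c'm))$. This function is supported in $m\lle K^2$ and satisfies $F(m),\,mF'(m)\ll c'/\Theta$. Its integral over $\R^+$ is negligible by \eqref{eq:orth}. Hence the sum of $F$ over the positive integers in any residue class is $\lle c'/\Theta$. Next,
\begin{equation*}
\frac{\varphi(m)}{m}\delta_{(m,qc_3c_4)=1}=\sum_{d\mid m}\frac{\mu(d)(d,qc_3c_4)}{d},\qquad
\sum_{d\le K^3}\frac{(d,qc_3c_4)}{d}\lle1.
\end{equation*}
We split $m$ into classes modulo $u_1u_2c'$ and use this expansion. The sum over $m$ is then
\begin{equation}\label{eq:pair2}
\lle u_1u_2c'\cdot\frac{c'(u_1u_2c_3c_4)^{1/2}}{u_1u_2c'^2}\cdot\frac{c'}{\Theta}
=\frac{c'\sqrt{u_1u_2c_3c_4}}{\Theta}.
\end{equation}
The geometric mean of \eqref{eq:pair1} and \eqref{eq:pair2} gives \eqref{eq:pairclaim}.
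\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Error terms}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Two types of terms are left: the partly diagonal ones, represented by \eqref{eq:goal1}, and the non-zero frequencies $T_1$.

\subsection{Partly diagonal terms}

\begin{lem}\label{lem:firsttype}
We have
\begin{equation*}
\sum_{m\le K^{4+\epsilon}}\frac{|\OO_j(m^2)|}{m}\lle K^{-1/2}.
\end{equation*}
\end{lem}

\begin{proof}
The relation $\lambda_f(m^2)=\sum_{d\mid m}\mu(d)\lambda_f^2(m/d)$, together with \eqref{eq:petersson} and \eqref{eq:average}, gives
\begin{equation*}
\OO_j(m^2)=\sum_{d\mid m}\mu(d)\OO_j'(m/d),\qquad
\OO_j'(m):=\sum_{c=1}^\infty\frac{S(m,m;c)}{c}\JJ_{\phi_j}\left(\frac mc\right).
\end{equation*}
By Lemma \ref{lem:bessel} and the Cauchy-Schwarz inequality, it suffices to show that
\begin{equation}\label{eq:meansquare}
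\frac1M\sum_{M\le m<2M}\Biggl|\sum_{B\le c<2B}\frac{W^\pm_{\phi_j}(m/c)}{\sqrt{cm}}\sideset{}{^*}\sum_{a\Mod c}e\left(m\frac{a+\bar a\pm2}{c}\right)\Biggr|^2\lle\frac1K
\end{equation}
for $M\lle K^4$ and $B\lle M/K^2$. Note that $B^2\lle M$.

For $\alpha\in\Q/\Z$ let $N(\alpha)$ be the number of pairs $(a,c)$ above with $(a+\bar a\pm2)/c\equiv\alpha$. We majorize the sum over $m$ by a smooth one, open the square and apply Poisson summation. Distinct values of $\alpha$ are at least $(2B)^{-2}$ apart. So the left-hand side of \eqref{eq:meansquare} is
\begin{equation*}
\ll\frac1{BM}\sum_{\alpha,\alpha'}\frac{N(\alpha)N(\alpha')}{(1+M\|\alpha-\alpha'\|)^2}\lle\frac1{BM}\sum_\alpha N(\alpha)^2.
\end{equation*}

Given $\alpha$ and $c$, the class $a$ is a root of a monic quadratic polynomial modulo $c$. There are $O(c^\epsilon t(c))$ roots, where $t(c)^2$ is the largest square dividing $c$. Also, the denominator $d$ of $\alpha$ divides $c$. Thus
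\begin{equation*}
\sum_\alpha N(\alpha)^2\lle\sum_{d<2B}d\Biggl(\sum_{c<2B,\ d\mid c}t(c)\Biggr)^2\lle B\sum_{c<2B}t(c)^2\ll B^{5/2}.
\end{equation*}
Finally, $B^{3/2}/M\lle M^{1/2}K^{-3}\lle K^{-1}$.
\end{proof}

\subsection{Non-zero frequencies}

\begin{lem}\label{lem:secondtype}
We have $T_1\lle q^{-1/2}K^{-1/3}$.
\end{lem}

\begin{proof}
Fix the signs of the $\ell_j$, a box $c_j\asymp C_j$ and a range $R\le|r|<2R$. Let $T_1(R)$ be the corresponding part of $T_1$. By \eqref{eq:sizes} and \eqref{eq:range},
\begin{equation}\label{eq:RZ}
R=Z\rho\sigma/y,\qquad Z\lle K^2y.
\end{equation}

\emph{Small frequencies.} Let $Z<1$. Lemma \ref{lem:support} gives $\sum_r|\KK(\bc;r)|\ll R$ for every $\bc$. For fixed $c_2,c_3,c_4$, the condition $|\beta|\sqrt X\lle1$ leaves $\lle1+C_1/K^2\lle1$ values of $c_1$. Hence
\begin{equation*}
T_1(R)\lle\frac{R}{(q\Lambda)^{1/2}C_1}\lle\frac{\rho}{y(q\Lambda)^{1/2}}\cdot\frac{y}{K^2}\sqrt{\frac q\rho}\lle q^{-1/2}K^{-2}.
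\end{equation*}

From now on $Z\ge1$. By \eqref{eq:stationary},
\begin{equation}\label{eq:T1S}
T_1(R)=\frac{\mathcal S}{C(q\Lambda Z)^{1/2}},\qquad
\mathcal S:=\sum_{R\le|r|<2R}\sum_{\bc}U_r(\bc)\prod_p\KK_p^*(\bc;r).
\end{equation}

\emph{Common factors of the moduli.} For given $r$ write $c_j=g_jm_j$ with $g_j\mid(qr)^\infty$ and $(m_j,qr)=1$. By Lemma \ref{lem:reciprocity}, the product over $p\nmid qr$ is the characteristic function of pairwise coprime $m_1,\dots,m_4$. By the same lemma,
\begin{equation*}
\Phi(\bm):=\prod_{p\mid qr}\KK_p^*(g_1m_1,\dots,g_4m_4;r)
\end{equation*}
depends only on $\bm$ modulo $r$. We regard $\Phi$ as a function on $(\Z/r\Z)^4$, equal to zero unless all $m_j$ are units.

Put $D=D(\bg)$. By Lemma \ref{lem:support} we have $|\Phi|\le D$, and $\Phi$ vanishes unless $\bg$ is linked and $D\mid r$. Conversely, these two conditions imply $g_j\mid(qr)^\infty$. So we may sum first over all linked $\bg$, and then over the multiples $r$ of $D$.

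The condition that the $m_j$ be coprime to each other and to $q$ is detected by a sum $\sum_{d_j\mid m_j}\mu_q(\bd)$. Here $\mu_q$ is multiplicative and supported on quadruples of squarefree numbers. A prime dividing exactly $i$ of the $d_j$ contributes to $\mu_q$ the factor $(-1)^i$ if it divides $q$, and $(-1)^i(1-i)$ otherwise. Thus $\mu_q(\bd)\lle1$, and only linked $\bd$ occur.

We now have $c_j=g_jd_jz_j$, where the integer $z_j$ has size $L_j:=C_j/(g_jd_j)$. We may assume $L_j\gg1$. Put
\begin{equation*}
Y_j:=y_j\sqrt{q/q_j}\gge1,\qquad N_j:=g_jd_jY_j,\qquad\Xi_j:=\frac{N_j}{(g_j,D)^{1/2}}.
\end{equation*}
For given $\bg$ and $\bd$ we number the indices so that
\begin{equation}\label{eq:choice}
\Xi_1\Xi_2\le(\Xi_1\Xi_2\Xi_3\Xi_4)^{1/2}.
\end{equation}
Fix $z_3,z_4$ and consider
\begin{equation}\label{eq:Sigmatrivial}
\Sigma(r):=\sum_{z_1,z_2}\Phi(d_1z_1,\dots,d_4z_4)U_r(\bc)\ll DL_1L_2.
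\end{equation}
Let $B:=\ell_3c_4+\ell_4c_3$.

\emph{The case $B=0$.} There are $O((L_3L_4)^{1/2})$ such pairs $z_3,z_4$, and $O(R/D)$ values of $r$. By \eqref{eq:Sigmatrivial} and \eqref{eq:sizes}, their contribution to $\mathcal S$ for given $\bg,\bd$ is
\begin{equation*}
\lle RL_1L_2(L_3L_4)^{1/2}\lle\frac{RC\Lambda^{1/2}}{K^2}\prod_j(g_jd_j)^{-1/2}.
\end{equation*}
In the sum of $\prod_jg_j^{-1/2}$ over linked quadruples, the Euler factor at $p\nmid q$ is $1+O(1/p)$. As $g_j\le K^3$, this sum is $\lle1$, and the same holds for $\bd$. By \eqref{eq:RZ} the contribution to $T_1(R)$ is
\begin{equation*}
\lle\frac{R}{(qZ)^{1/2}K^2}\lle q^{-1/2}K^{-1}.
\end{equation*}

\emph{The case $B\ne0$.} We may assume that $d_1,\dots,d_4,z_3,z_4$ are coprime to $r$, since otherwise $\Sigma(r)=0$. Write $|r|=r_0r_1$, where $r_0$ is the largest divisor of $r$ composed of primes dividing $2qBg_1g_2g_3g_4$. Then $D\mid r_0$. Let $r_2$ be the product of the prime powers $p^a\,\|\,r_1$ with $a\ge2$.

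As a function of $(z_1,z_2)$ we have $\Phi=\Phi_0\Phi_1$, where $\Phi_i$ has period $r_i$ and $|\Phi_0|\le D$. On units, $\Phi_1=\prod_{p\mid r_1}e_p(-\beta^2P/r)$. For $p\mid r_1$ the number $\ell_3/c_3+\ell_4/c_4=B/(c_3c_4)$ is a $p$-adic unit, and so are $q_0,\ell_1,\ell_2$. After multiplying $z_1$ and $z_2$ by suitable units, the factor at $p$ therefore takes the form considered in Lemma \ref{lem:complete}. Hence the unnormalized finite Fourier transforms satisfy
\begin{equation}\label{eq:transforms}
\widehat\Phi_1(u,v)\lle r_1r_2^{1/2},\qquad\sum_{u,v\Mod{r_0}}|\widehat\Phi_0(u,v)|^2\le D^2r_0^4.
\end{equation}

Let $\widehat U$ be the Fourier transform of $U_r$ in the variables $z_1,z_2$. Poisson summation modulo $|r|$ gives
\begin{equation*}
\Sigma(r)=\frac1{r^2}\sum_{u,v\in\Z}\widehat U\left(\frac u{|r|},\frac v{|r|}\right)\widehat\Phi_0(\bar r_1u,\bar r_1v)\widehat\Phi_1(\bar r_0u,\bar r_0v).
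\end{equation*}
We have $\sqrt X|\partial\beta/\partial z_1|\asymp K^2y_1/L_1$. So \eqref{eq:U} shows that
\begin{equation*}
\widehat U\lle\kappa L_1L_2,\qquad\kappa:=\min(1,Z/K^2).
\end{equation*}
By \eqref{eq:sizes} and \eqref{eq:RZ},
\begin{equation*}
\frac{R}{L_j}\left(1+\frac{K^2y_j}{Z}\right)=g_jd_j\frac{\rho\sigma(Z+K^2y_j)}{yC_j}\lle g_jd_j\frac{\rho K^2}{C_j}\lle N_j.
\end{equation*}
Thus, by \eqref{eq:U} and partial integration, we may restrict to $|u|\lle N_1$ and $|v|\lle N_2$.

In this range, the Cauchy-Schwarz inequality and \eqref{eq:transforms} give
\begin{equation*}
\sum_{u,v}|\widehat\Phi_0(\bar r_1u,\bar r_1v)|\lle Dr_0^2\prod_{j=1}^2\left(N_j\left(1+\frac{N_j}{r_0}\right)\right)^{1/2}\lle Dr_0^2\,\Xi_1\Xi_2.
\end{equation*}
In the last step we used $(g_j,D)\le r_0$ and $(g_j,D)\lle N_j$. Consequently,
\begin{equation}\label{eq:Sigmapoisson}
\Sigma(r)\lle DL_1L_2\frac{\kappa r_0r_2^{1/2}\Xi_1\Xi_2}{R}.
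\end{equation}
We combine \eqref{eq:Sigmapoisson} and \eqref{eq:Sigmatrivial} with the exponents $2/3$ and $1/3$. As $r$ varies there are $\lle1$ possible values of $r_0$, and $r_2$ is squarefull. Therefore
\begin{equation*}
\sum_rr_0^{2/3}r_2^{1/3}\ll R\sum_{r_0}r_0^{-1/3}\sum_{r_2}r_2^{-2/3}\lle RD^{-1/3}.
\end{equation*}
Now sum over $z_3,z_4$, and use \eqref{eq:choice} together with $\prod_jY_j=yq/\sigma$. The contribution of the case $B\ne0$ to $\mathcal S$ is
\begin{equation}\label{eq:Sfinal}
\lle C\kappa^{2/3}\left(\frac{Ryq}{\sigma}\right)^{1/3}\sum_{\bd}\prod_jd_j^{-2/3}\sum_{\bg}D^{2/3}\prod_jg_j^{-2/3}(g_j,D)^{-1/6},
\end{equation}
where $\bd$ and $\bg$ run over linked quadruples with entries at most $K^3$.

The sum over $\bd$ is $\lle1$, as before. In the sum over $\bg$ the summand is multiplicative, and it is at most $1$ because $D\mid g_1g_2g_3g_4$. So the primes dividing $q$ contribute a factor $\lle1$. Let $p\nmid q$ divide the $g_j$ with exponents $a_1\ge a_2\ge a_3\ge a_4$ in some order, where $a_2\ge1$. Then $p^\delta\,\|\,D$ with $\delta=a_2+a_3+a_4$, and $\sum_j\min(a_j,\delta)\ge\delta+1$. The exponent of $p$ in the summand is at most
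\begin{equation*}
\frac{2\delta}3-\frac{2(a_1+\delta)}{3}-\frac{\delta+1}{6}=-\frac{4a_1+\delta+1}{6}\le-1.
\end{equation*}
Summing over the exponents, we see that the Euler factor is $1+O(1/p)$. Hence the sum over $\bg$ is also $\lle1$.

By \eqref{eq:RZ} we have $Ryq/\sigma=Z\rho q$. Inserting \eqref{eq:Sfinal} into \eqref{eq:T1S}, we obtain the contribution
\begin{equation*}
\lle\frac{(\rho q)^{1/3}}{(q\Lambda)^{1/2}}\,Z^{-1/6}\min\left(1,\frac{Z}{K^2}\right)^{2/3}\lle q^{-2/3}K^{-1/3}.\qedhere
\end{equation*}
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Estimate \eqref{eq:goal1} follows from Lemma \ref{lem:firsttype}. Estimate \eqref{eq:goal2} follows from \eqref{eq:poisson} and Lemmas \ref{lem:unpaired}, \ref{lem:paired} and \ref{lem:secondtype}. Lemmas \ref{lem:reduction} and \ref{lem:diagonal} then give \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nonvanishing}]
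Choose a non-zero $h\ge0$ supported in $\mathcal U\cap\Omega$. By Theorem \ref{mainthm}, the left-hand side of \eqref{eq:main} is positive and $\gg K^4\log K$. Estimating \eqref{eq:afe} trivially, we get $L(\ff,1/2)\lle K^4$. Moreover, $\omega(f_j)\lle K^{-1}$ by \cite{HL}. So each term of the sum is real and $\lle1$, and at least $K^{4-\epsilon}$ terms must be positive.
\end{proof}

\end{document}
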